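\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
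\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fe}{\mathfrak e}
\newcommand{\XP}{\mathscr X_{\overline{\fP}}}
\newcommand{\XK}{X_{\overline K}}

\title{Uniform Picard rank jumps for K3 surfaces over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tayou proved that the Picard rank of a K3 surface over a number field jumps at infinitely many primes. We make this theorem uniform. If the geometric Picard rank is at most $19$, then at least $cM-|S|$ reductions acquire a divisor class which multiplies the discriminant of the Picard lattice by at most $M$. Here $S$ is the finite set of excluded places, and $c>0$ is an absolute constant: it does not depend on the surface, its height, its Picard lattice or the number field. Under Schinzel's hypothesis, linear growth in $M$ is best possible. The proof rests on a functional equation for a series with nonnegative terms attached to a point of a GSpin Shimura variety.
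\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a K3 surface $X$ over a number field $K$. Write $\rho$ for the rank of $\Pic(\XK)$ and $\Delta$ for the absolute value of its discriminant. Fix a finite set $S$ of places, containing the archimedean ones and those dividing $2\Delta$, such that $X$ has a smooth projective model $\mathscr X$ over $\cO_{K,S}$. For $\fP\notin S$, specialization makes $\Pic(\XK)$ a sublattice of the Picard lattice of the geometric fiber $\XP$. The primes at which the rank goes up form the \emph{arithmetic Noether--Lefschetz locus} $NL$.

The set $NL$ often has density zero; see \cite{Cha14,CEJ,Hua} for its density. Nevertheless it is always infinite. After the work of Charles \cite{Cha18} and Shankar--Tang \cite{ST} in large Picard rank, this was proved by Shankar--Shankar--Tang--Tayou \cite{SSTT} for surfaces with potentially good reduction everywhere, and by Tayou \cite[Theorem 1.1]{Tay} in general. The estimates in these proofs depend on the surface. They do not say how complicated the first new divisor class may be when $X$ varies.

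To measure this, let $D^\perp$ be the component of $D\in\Pic(\XP)$ orthogonal to $\Pic(\XK)_\Q$, and put
\[
\delta_\fP=\min\{-(D^\perp)^2 : D\in \Pic(\XP),\ D^\perp\neq0\}\in(0,\infty].
\]
Thus $\delta_\fP$ is finite exactly when $\fP\in NL$. In that case $\Delta\delta_\fP$ is the least absolute discriminant of a lattice $\Pic(\XK)+\Z D$ of rank $\rho+1$. Our main result is the following.

\begin{theorem}\label{t:K3}
There is an absolute constant $c>0$ such that, for all $K$, $X$, $S$ as above with $\rho\leq 19$ and all $M\geq1$,
\[
\#\{\fP\notin S:\ \delta_\fP\leq M\}\ \geq\ cM-|S|.
\]
Moreover, $cM$ may be replaced by $c\min(\Delta_0M,\,M^{11-\rho/2})$, where $\Delta_0$ is the product of the primes dividing $\Delta$ to an odd power.
\end{theorem}

In particular, every such surface has a jump prime with $\delta_\fP\leq 2|S|/c$. To our knowledge, no bound independent of the height of $X$ was known, even for a fixed Picard lattice and a fixed field. Letting $M\to\infty$ gives a new proof that $NL$ is infinite when $\rho\leq19$. Theorem \ref{t:K3} is deduced from Theorem \ref{t:gspin}, which treats GSpin Shimura varieties of any dimension.

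\subsection{The size of the jump primes}
The proof also locates the first jump primes. Let $h(X)\geq0$ be the height of the period point of $X$ with respect to the line bundle of modular forms of weight one; see \S\ref{ss:levels} and \S\ref{ss:period}.

\begin{theorem}\label{t:size}
There is an absolute constant $c'$ such that, if $\rho\leq19$ and $N\geq|S|$ is an integer, then at least $N$ primes $\fP\in NL$ satisfy
\[
\log \mathrm N\fP\leq c'\,[K:\Q]\,\Delta^{1/2}N^{10-\rho/2}\,(1+h(X)+\log N).
\]
\end{theorem}

The closest earlier quantitative result is that of David--Fu--Wang \cite{DFW}. For the Kummer surface of a product of two non-isogenous elliptic curves, they find $\gg(\log\log x)^{\eta}$ jump primes of norm at most $x$, for each $\eta<1/2$, with constants depending on the curves. For these surfaces Theorem \ref{t:size} gives $\gg\log x/\log\log x$, and Theorem \ref{t:K3} gives a uniform version of the theorem of Charles \cite{Cha18}.

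\begin{corollary}\label{c:elliptic}
Let $E,E'$ be elliptic curves over $K$ which are not geometrically isogenous. Let $S$ be a finite set of places containing those above $2$ and $\infty$ and those where $E$ or $E'$ has bad reduction. For all $M\geq1$, there are at least $cM-|S|$ primes outside $S$ at which the geometric reductions of $E$ and $E'$ are related by an isogeny of degree at most $M$.
\end{corollary}

\subsection{Optimality}
We show in \S\ref{ss:optimal} that Theorem \ref{t:K3} fails for every surface with $\rho=20$, and that the term $|S|$ cannot be replaced by a constant. We also show, assuming Schinzel's Hypothesis H, that $cM$ cannot be replaced by a function of $M$ growing faster than linearly. We have no unconditional proof of this last statement. The count by norm in Theorem \ref{t:size} is not expected to be sharp.

\subsection{Strategy of the proof}
As in \cite{SSTT,Tay}, we intersect the period point $Y$ with the special divisors on an integral model of a GSpin Shimura variety, and we express local intersection numbers through decreasing chains of lattices. The chains at primes of bad reduction were introduced in \cite{Tay}.

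We use Kudla's Green functions \cite{Kud97,KRY} in place of the automorphic ones. An archimedean place then contributes a chain of Euclidean lattices too. Adding the theta series of all these lattices and some positive boundary terms, we obtain a nonholomorphic modular form whose only negative contribution is $-h(Y)-\frac12\log y$. The passage between the two kinds of Green functions is due to Ehlen--Sankaran \cite{ES}. Nonholomorphic boundary terms go back to Hirzebruch--Zagier \cite{HZ}; see also \cite{BHKRY,EGT}. We prove the modularity statement that we need from the results on Borcherds products in \cite{HMP,BZ}.

The substitution $\tau\mapsto-1/\tau$ shows that the total contribution of the lattices at scale $M$, suitably normalized, is close to $h(Y)+\frac12\log M$. Positivity makes the error uniform. Comparing this formula with itself at smaller scales, we find that a fixed proportion of the total comes from lattices whose minimum is comparable to $M$. The lattices of this kind at one place are all detected by a single Fourier coefficient, and Parseval's identity then forces many places to occur. This last step is a mean square form of the diophantine bound of \cite{SSTT}.

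\subsection{Organization of the paper}
Section \ref{s:gspin} collects the results we use on GSpin Shimura varieties and describes the special divisors at the boundary. In Section \ref{s:mod} we define the local lattices and prove modularity. Section \ref{s:main} states four estimates, deduces the main theorem for Shimura varieties, and proves the two global estimates. The two local estimates are proved in Section \ref{s:local}. Section \ref{s:app} returns to K3 surfaces.

\section{GSpin Shimura varieties: special divisors and compactifications}\label{s:gspin}

Let $(L,Q)$ be a maximal even lattice of signature $(b,2)$ with $b\geq1$, and let $(\lambda.\lambda')=Q(\lambda+\lambda')-Q(\lambda)-Q(\lambda')$. We put
\[
n=b+2,\qquad k=n/2\geq 3/2,\qquad \Delta_L=|L^\vee/L|.
\]
Discriminants are Gram determinants of the bilinear form. \emph{In Sections \ref{s:gspin}--\ref{s:local}, the constants implied by $O(\cdot)$, $\ll$ and $\gg$ depend only on $b$.}

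\subsection{The integral model}\label{ss:model}
Let $\cM$ be the normal flat model over $\Z$ of the GSpin Shimura variety of $L$. It carries the Kuga--Satake abelian scheme $\cA$ and the line bundle $\cL$ of modular forms of weight one. For $\mu\in L^\vee/L$ and a scheme $Z\to\cM$, one has a set $V_\mu(\cA_Z)$ of special quasi-endomorphisms. For $m>0$, the pairs $(Z\to\cM,\lambda)$ with $\lambda\in V_\mu(\cA_Z)$ and $Q(\lambda)=m$ are classified by a finite unramified stack over $\cM$. It defines an effective Cartier divisor $\cZ(m,\mu)$.

We use the following facts from \cite[\S\S4.3--4.5]{AGHMP}; see also \cite[\S6]{HMP}. In them, $Z$ is the spectrum of an Artinian local ring with residue field $\overline\F_p$.

\begin{enumerate}
\item[(V1)] The union $V^\vee(\cA_Z)$ of the $V_\mu(\cA_Z)$ is a positive definite lattice. The $V_\mu(\cA_Z)$ are the fibers of a homomorphism to $L^\vee/L$, and $Q\equiv Q(\mu)\bmod\Z$ on $V_\mu(\cA_Z)$. For $\ell\neq p$, the $\ell$-adic realization embeds $V^\vee(\cA_Z)$ isometrically in $L^\vee\otimes\Z_\ell$. In particular its rank is at most $n$.
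\item[(V2)] There is a maximal lattice $L^\diamond\supset L$ of signature $(b^\diamond,2)$ which is self-dual at $p$, and a morphism $\cM\to\cM^\diamond$. If $L'$ is the orthogonal complement of $L$ in $L^\diamond$, there is an isometry
\[
V_0(\cA^\diamond_Z)\simeq\bigsqcup_{(\mu,\mu')\in L^\diamond/(L\oplus L')}V_\mu(\cA_Z)\times(\mu'+L').
\]
\item[(V3)] Over $\Z_{(p)}$, the stack $\cM^\diamond$ carries a vector bundle of rank $b^\diamond+2$ with a perfect pairing and an isotropic line subbundle $\mathrm{Fil}^1$. The de Rham realization maps $V_0(\cA_Z^\diamond)$ to the sections of $(\mathrm{Fil}^1)^\perp$ over $Z$, compatibly with the pairings.
\end{enumerate}

\subsection{Borcherds products}
Write $\tau=x+iy$ and $q=e^{2\pi i\tau}$. Let $\rho_L$ be the Weil representation on $\C[L^\vee/L]$. It is unitary for the norm in which the standard basis $(\fe_\mu)$ is orthonormal.

Let $r\in\{0,1,2\}$. Let $P$ be an even lattice of signature $(b-r,2-r)$ whose discriminant form is identified with that of $L$, and let $z\subset P_\R$ be a maximal negative definite subspace. Put $R_z(\lambda)=-2Q(\lambda_z)\geq0$, where $\lambda_z$ is the projection of $\lambda$ to $z$. The form $Q+uR_z$ is positive definite for $u\geq1$. The Siegel theta function
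\[
\vartheta_{P,z}(\tau)=y^{1-r/2}\sum_{\lambda\in P^\vee}e^{-2\pi yR_z(\lambda)}q^{Q(\lambda)}\fe_\lambda
\]
transforms with weight $k-2$ under $\rho_L$ \cite[Theorem 4.1]{Bor98}.

Let $f=\sum c_f(m,\mu)q^m\fe_\mu$ be weakly holomorphic of weight $2-k$ for $\overline\rho_L$. Let $\mathcal F_{y_0}$ be the part $y\leq y_0$ of the standard fundamental domain, and let $\langle\,,\rangle$ be the standard bilinear pairing. The regularized theta lift is
\[
\mathcal J(f;P,z)=\lim_{y_0\to\infty}\Big(\int_{\mathcal F_{y_0}}\langle f,\vartheta_{P,z}\rangle\frac{dx\,dy}{y^2}-\mathbf 1_{r=0}\,c_f(0,0)\log y_0\Big).
\]
When $r=0$, we assume here that no nonzero vector of $P$ is orthogonal to $z$. A complex point of $\cM$ determines a pair $(P,z)$ with $r=0$ and $P$ in the genus of $L$.

Suppose that $f$ has integer coefficients. By \cite[Theorem A]{HMP}, after replacing $f$ by a positive multiple, there is a rational section $\psi(f)$ of $\cL^{c_f(0,0)}$ on $\cM$ such that
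\begin{equation}\label{e:borcherds}
\operatorname{div}\psi(f)=\sum_{m>0,\ \mu}c_f(-m,\mu)\cZ(m,\mu),\qquad -2\log\|\psi(f)\|=\mathcal J(f;P,z).
\end{equation}
We always give $\cL$ the normalization of the Petersson metric used in that theorem.

\subsection{Toroidal compactifications}\label{ss:tor}
A complete admissible cone decomposition $\Sigma$ gives a compactification $\cM^\Sigma$, proper over $\Z$, with flat boundary strata \cite[Theorem 4.1.5]{MP19}. Fix a prime $p$ and work over $\Z_{(p)}$.

Let $\cB$ be a locally closed boundary stratum of codimension one. It is attached to a primitive isotropic sublattice $I$, of rank $r\in\{1,2\}$, of a lattice in the genus of $L$. By maximality, that lattice is the orthogonal sum of $P=I^\perp/I$ and $r$ hyperbolic planes containing $I$. There are two cases.
\begin{itemize}
\item Type II ($r=2$). Put $z=0$ and $\Gamma=P^\vee$, and let $\cG$ be the universal elliptic curve over the moduli stack of elliptic curves.
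\item Type III ($r=1$). The stratum also determines a rational negative line $z\subset P_\R$. Put $\Gamma=P^\vee\cap z^\perp$ and $\cG=\mathbb G_m$.
\end{itemize}
In both cases $\Gamma$ is positive definite of rank less than $n$, and $C=\Hom(\Gamma,\cG)$ is smooth over $\Z_{(p)}$. A nonzero $\lambda\in\Gamma$ defines a homomorphism $C\to\cG$, whose kernel $C_\lambda$ is a Cartier divisor flat over $\Z_{(p)}$. Let $\mathbf U$ be the unipotent radical of the stabilizer of $I$. We use the following known descriptions.

\begin{enumerate}
\item[(B1)] The completion of $\cM^\Sigma$ along $\cB$ has an \'etale cover, the \emph{chart}, which is the completion of a line bundle over $C$ along its zero section. We write $w$ for a local equation of the zero section. Let $\ell\neq p$. Once the $\ell$-power torsion of $\cG$ is adjoined, the tower of $\ell$-power level structures over the chart has as group an open subgroup of $\mathbf U(\Q_\ell)$. It is obtained by pulling back along the maps $[\ell^j]:C\to C$ and extracting $\ell$-power roots of $w$, up to units. See \cite[\S4.1]{MP19}, \cite[\S8]{HMP} and \cite[\S\S2.2--2.3]{Tay}.
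\item[(B2)] Over $\C$, the closure of $\cZ(m,\mu)$ is, on the chart, the inverse image of the divisor
\[
C(m,\mu)=\sum_{\lambda\in\Gamma\cap(\mu+P),\ Q(\lambda)=m}C_\lambda
\]
of $C$. See \cite[\S\S3--4]{BZ} and \cite[\S2.4]{Tay}.
\item[(B3)] There is $\kappa_\cB>0$, independent of $f$, such that the order of $\psi(f)$ along $\cB$ is $\kappa_\cB\mathcal J(f;P,z)$. This follows from \cite[Theorem 13.3]{Bor98} in type III and from \cite[Theorem 2.1]{Kud16} in type II; see \cite[Definition 4.18 and Theorem 5.5]{BZ} for this formulation.
\end{enumerate}
In (B3), $\cL$ is given its canonical extension in characteristic zero. This extends uniquely over all of $\cB$, because $\cM^\Sigma$ is regular along $\cB$ by (B1).

\subsection{Special divisors along the boundary}
We need (B2) integrally. For $\mu=0$ and $m$ prime to $p$, this is in \cite[\S2.4]{Tay}. The following argument covers all indices.

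\begin{proposition}\label{p:boundary}
For all $m>0$ and all $\mu$, the closure of $\cZ(m,\mu)$ is, on the chart over $\Z_{(p)}$, the inverse image of $C(m,\mu)$.
\end{proposition}

\begin{proof}
We first show that the closure does not contain the generic point $\xi$ of $C_{\F_p}$, viewed in the zero section. The completed local ring of the chart at $\xi$ is regular with parameters $p$ and $w$. Suppose that the closure contains $\xi$, and normalize one of its branches there. We obtain a point of $\cM$ over a complete discretely valued field $\mathbb K$, whose residue field is finite over that of $\xi$ and in which $w$ has finite positive valuation. After a finite extension of $\mathbb K$, this point carries a special quasi-endomorphism $\lambda$ with $Q(\lambda)=m$. For $\ell\neq p$, the $\ell$-adic realization of $\lambda$ is Galois invariant.

Adjoin to $\mathbb K$ the $\ell$-power torsion of $\cG$; this extension is unramified. The coverings $[\ell^j]:C\to C$ are connected on geometric fibers, and $\xi$ is generic. Hence the division points of $\xi$ generate residue extensions of full degree, up to a factor bounded in $j$. Likewise, an $\ell^j$-th root of a unit multiple of $w$ gives ramification index $\ell^j$, up to a bounded factor. By (B1), the image of the Galois group therefore contains an open subgroup of $\mathbf U(\Q_\ell)$. The vectors fixed by such a subgroup lie in $I\otimes\Q_\ell$, which is isotropic. This contradicts $m>0$.

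Now take a small affine $\Spec A$ \'etale over $C$. Let $g=\sum g_jw^j\in A[[w]]$ be an equation of the closure, and let $g'\in A$ be an equation of $C(m,\mu)$. By (B2) and faithful flatness, $g'$ divides every $g_j$ in $A\otimes\Q$, and $g_0/g'$ is a unit there. Since $A/(g')$ is flat over $\Z_{(p)}$, all the $g_j/g'$ lie in $A$. By the first part, $g_0/g'$ does not vanish on any component of $\Spec A/(p)$. It is therefore a unit of the regular ring $A$, and $g/g'$ is a unit of $A[[w]]$.
\end{proof}

\section{Local lattices and modularity}\label{s:mod}

Let $K$ be a number field of degree $d$. Let $Y\in\cM(K)$ be \emph{generic}, meaning that it lies on no divisor $\cZ(m,\mu)$. By a \emph{place} we mean, until Section \ref{s:app}, a prime of $K$ or an embedding $\sigma:K\to\C$.

\subsection{The lattices attached to a point}\label{ss:levels}
Let $\fP$ be a prime above $p$. Choose a finite extension of $K_\fP$ over whose integers $Y$ extends to $\cM^\Sigma$, taking $K_\fP$ itself whenever $Y$ already extends to $\cM$ over its integers. Let $\cO$ be the ring of integers of the completed maximal unramified extension of this field. Let $\varpi$ be a uniformizer, $\ord$ the normalized valuation and $e_\fP=\ord(p)$. Put
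\[
a_\fP=\frac{[K_\fP:\Q_p]\log p}{d\,e_\fP}.
\]
If no extension was made, then $a_\fP=d^{-1}\log\mathrm N\fP$.

We call $\fP$ \emph{good} if the closed point of $\Spec\cO$ maps to $\cM$, and \emph{bad} otherwise. There are finitely many bad primes. For a good prime and $j\geq1$, put
\[
\Lambda_{\fP,j}=V^\vee(\cA_{\cO/\varpi^j}).
\]
For a bad prime, refine $\Sigma$ so that the closed point maps to a stratum $\cB$ of codimension one \cite[Proposition 4.2]{Tay}. Write $r_\fP,P_\fP,z_\fP$ for its data. Lifting $Y$ to the chart gives a point $\chi\in C(\cO)$ and a nonzero element $w(Y)\in\varpi\cO$. Put
\[
\Lambda_{\fP,j}=\ker\big(\chi:\Gamma\to\cG(\cO/\varpi^j)\big),\qquad \beta_\fP=a_\fP\kappa_\cB\ord w(Y)>0.
\]

In both cases the lattices decrease with $j$ and map to $L^\vee/L$. The intersection multiplicity of $\Spec\cO$ with the closure of $\cZ(m,\mu)$ is
\begin{equation}\label{e:mult}
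\sum_{j\geq1}\#\{\lambda\in\Lambda_{\fP,j}:\ Q(\lambda)=m,\ \lambda\mapsto\mu\}.
\end{equation}
At a bad prime this is Proposition \ref{p:boundary}. At a good prime, the stack defining $\cZ(m,\mu)$ is finite and unramified over $\cM$. Its pullback to $\cO$ is thus a disjoint union of schemes $\Spec\cO/\varpi^j$, one for each $\lambda$ in the special fiber, where $j$ is the largest order to which $\lambda$ lifts. This gives \eqref{e:mult}.

An embedding $\sigma$ determines a pair $(L_\sigma,z_\sigma)$. Write $R_\sigma=R_{z_\sigma}$. Since $Y$ is generic, $R_\sigma(\lambda)>0$ for all nonzero $\lambda\in L_\sigma^\vee$. For $u\geq1$, let $\Lambda_{\sigma,u}$ be the Euclidean lattice $(L_\sigma^\vee,Q+uR_\sigma)$.

A \emph{level} is a pair $\alpha=(\fP,j)$ or $\alpha=(\sigma,u)$. We define a measure $d\alpha$ on the set of levels by giving $(\fP,j)$ the mass $a_\fP$, and using $\frac1{2d}\frac{du}u$ at each $\sigma$. Every level has a Euclidean lattice $\Lambda_\alpha$ of rank at most $n$.

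Finally, the height of $Y$ is
\[
h=h(Y)=\sum_\fP a_\fP\ord(s)-\frac1d\sum_\sigma\log\|s\|_\sigma,
\]
where $s$ is any nonzero element of the fiber of $\cL$ at $Y$.

\subsection{The theta series of a point}
Consider the formal Fourier series
\begin{align*}
\Theta(\tau)={}&\sum_{\fP}a_\fP\sum_{j\geq1}\ \sum_{0\neq\lambda\in\Lambda_{\fP,j}}q^{Q(\lambda)}\fe_\lambda\\
&+\frac1{2d}\sum_\sigma\ \sum_{0\neq\lambda\in L_\sigma^\vee}\Big(\int_1^\infty e^{-2\pi yuR_\sigma(\lambda)}\frac{du}u\Big)q^{Q(\lambda)}\fe_\lambda+B(\tau),
\end{align*}
where the boundary term is
\[
B(\tau)=\sum_{\fP\text{ bad}}\beta_\fP\,y^{-r_\fP/2}\sum_{\lambda\in P_\fP^\vee}\Big(\int_1^\infty e^{-2\pi yuR_{z_\fP}(\lambda)}\frac{du}{u^{1+r_\fP/2}}\Big)q^{Q(\lambda)}\fe_\lambda.
\]
Each Fourier coefficient of $\Theta$ is a convergent sum of nonnegative terms.

\begin{theorem}\label{t:mod}
The series $\Theta$ converges absolutely on the upper half plane, and
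\[
\Phi(\tau)=\Theta(\tau)-\big(h+\tfrac12\log y\big)\fe_0
\]
transforms with weight $k$ under $\rho_L$.
\end{theorem}

\begin{proof}
Put
\[
\vartheta=\frac1{2d}\sum_\sigma\vartheta_{L_\sigma,z_\sigma}+\sum_{\fP\text{ bad}}\beta_\fP\vartheta_{P_\fP,z_\fP}.
\]
The lowering operator $\nabla=-2iy^2\partial/\partial\overline\tau$ sends $g(y)q^m$ to $y^2g'(y)q^m$. Differentiating term by term gives $\nabla\Phi=-\vartheta$.

\emph{Step 1.} We write $\Phi=\Pi+G$, where $\Pi$ is a formal power series in $q$ with constant coefficients and $G$ is a smooth function. In each archimedean term with $Q(\lambda)>0$, split the integral as
\[
\int_1^\infty e^{-2\pi uR_\sigma(\lambda)}\frac{du}u+\int_y^1e^{-2\pi uR_\sigma(\lambda)}\frac{du}u.
\]
Let $\Pi$ consist of the first summands, the terms from the $\Lambda_{\fP,j}$, and $-h\fe_0$. The second summand is at most $|\log y|\,e^{-2\pi\min(1,y)R_\sigma(\lambda)}$ in absolute value. On nonzero vectors with $Q\leq0$, the function $R_\sigma\geq Q+R_\sigma$ is bounded away from zero. So the remaining series $G$ is dominated by theta series of positive definite forms, and converges locally uniformly with its derivatives. It satisfies $\nabla G=-\vartheta$, $G(\tau+1)=\rho_L(\begin{smallmatrix}1&1\\0&1\end{smallmatrix})G(\tau)$ and $G_\mu=G_{-\mu}$.

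\emph{Step 2.} There is a smooth modular form $\widetilde G$ of weight $k$ with $\nabla\widetilde G=-\vartheta$, such that the holomorphic function $G-\widetilde G$ is meromorphic at the cusp. Indeed, multiply $G$ by a smooth function of $y$ equal to $0$ for $y\leq2$ and to $1$ for $y\geq3$. The product extends from the fundamental domain to a smooth modular form $G_1$, and $\vartheta+\nabla G_1$ vanishes near the cusp. On the compactified modular curve, the sheaf of forms of weight $k$ for $\rho_L$ has no $H^1$ after twisting by a large multiple of the cusp. Dolbeault's theorem therefore gives a smooth modular form $G_2$, meromorphic at the cusp, with $\nabla G_2=-\vartheta-\nabla G_1$. Take $\widetilde G=G_1+G_2$.

\emph{Step 3.} Let $f$ be as in \eqref{e:borcherds}. Compute the height of $Y$ with the section $\psi(f)$. By \eqref{e:borcherds}, \eqref{e:mult} and (B3),
\begin{align*}
c_f(0,0)h={}&\sum_\fP a_\fP\sum_{j\geq1}\sum_{0\neq\lambda\in\Lambda_{\fP,j}}c_f(-Q(\lambda),\lambda)\\
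&+\sum_{\fP\text{ bad}}\beta_\fP\mathcal J(f;P_\fP,z_\fP)+\frac1{2d}\sum_\sigma\mathcal J(f;L_\sigma,z_\sigma).
\end{align*}
Let $\CT\langle f,\Phi\rangle(y)$ be the constant Fourier coefficient of $\langle f,\Phi\rangle$. The archimedean and boundary terms of $\Theta$ contribute to it an amount tending to $0$ as $y\to\infty$. This follows by dominated convergence: $f$ has a finite principal part, its coefficients grow at most exponentially in $\sqrt m$, and $R_z\geq-2Q$. The displayed identity therefore says that
\[
\lim_{y_0\to\infty}\Big(\CT\langle f,\Phi\rangle(y_0)+\int_{\mathcal F_{y_0}}\langle f,\vartheta\rangle\frac{dx\,dy}{y^2}\Big)=0.
\]
Stokes' theorem for the invariant form $\langle f,\widetilde G\rangle d\tau$ shows that the integral equals $-\CT\langle f,\widetilde G\rangle(y_0)$. Hence
\[
\CT\langle f,\ \Pi+G-\widetilde G\rangle=0.
\]
This holds for every weakly holomorphic $f$ of weight $2-k$, since the forms with integer coefficients span \cite{McG}.

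By Serre duality, a formal Laurent series with exponents in $Q(\mu)+\Z$ in the component $\mu$, symmetric under $\mu\mapsto-\mu$ and orthogonal to all such $f$, is a weakly holomorphic form of weight $k$. For power series this is \cite[Theorem 3.1]{Bor99}, and the general case follows on multiplying by a power of the discriminant function. So $\Pi+G-\widetilde G$ is such a form. Hence $\Pi$ converges, and $\Phi=(\Pi+G-\widetilde G)+\widetilde G$ is modular.
\end{proof}

\subsection{Euclidean lattices}
For a Euclidean lattice $(\Lambda,Q)$ and $t>0$, put $\theta_\Lambda(t)=\sum_{\lambda\in\Lambda}e^{-2\pi tQ(\lambda)}$ and $\theta^*_\Lambda=\theta_\Lambda-1$. Let $\min\Lambda$ be the least value of $Q$ on $\Lambda\setminus\{0\}$, or $\infty$ if $\Lambda=0$.

\begin{lemma}\label{l:theta}
Suppose that $\rk\Lambda\leq n$, and let $a$ be a positive integer.
\begin{enumerate}
\item $\theta^*_\Lambda(a^2t)\leq a^{-1}\theta^*_\Lambda(t)$.
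\item $\theta_\Lambda(t)\leq a^{\rk\Lambda}\theta_\Lambda(a^2t)$.
\item If $\rk\Lambda=n$, then $0\leq\theta_\Lambda(t)-t^{-k}(\disc\Lambda)^{-1/2}\leq a^{n-1}\theta_\Lambda(a^2t)$.
\item If $\min\Lambda\geq1/t$, then $\theta_\Lambda(t)\ll1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), group together the positive multiples of each primitive vector, and use $\sum_{j\geq1}g(aj)\leq a^{-1}\sum_{j\geq1}g(j)$ for decreasing $g\geq0$. The Poisson formula
\[
\theta_\Lambda(t)=t^{-\rk\Lambda/2}(\disc\Lambda)^{-1/2}\theta_{\Lambda^\vee}(1/t)
\]
gives (2). Combined with (1) for $\Lambda^\vee$, it gives (3). In (4), packing balls shows that there are $O(j^{n/2})$ vectors with $tQ(\lambda)\leq j$, for each $j\geq1$.
\end{proof}

Write $\beta(t)=\sum_\mu B_\mu(it)$. The definitions give
\begin{equation}\label{e:total}
\sum_\mu\Theta_\mu(it)=\int\theta^*_{\Lambda_\alpha}(t)\,d\alpha+\beta(t).
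\end{equation}
The component $\Theta_0(it)$ has a similar expression, with $\Lambda_\alpha$ replaced by the kernel of its map to $L^\vee/L$. It is a decreasing function of $t$. The contribution of a bad prime to $\beta(t)$, or to $B_0(it)$, is $t^{-r/2}$ times an integral, against a positive measure, of theta series of Euclidean lattices of rank $n-2r$, where $r\geq1$. Parts (1) and (2) of the lemma therefore give
\begin{equation}\label{e:scaling}
\Theta_0(ia^2t)\leq a^{-1}\Theta_0(it),\qquad \beta(t)\leq a^{n-1}\beta(a^2t).
\end{equation}

\section{The main estimates and the theorem for Shimura varieties}\label{s:main}

\begin{theorem}\label{t:gspin}
For each $b\geq1$ there is $c_b>0$ with the following property. Let $L$ be a maximal even lattice of signature $(b,2)$, let $K$ be a number field of degree $d$, and let $Y\in\cM(K)$ be generic, with $s$ bad primes. For all $M\geq1$, the number of good primes at which the reduction of $Y$ lies on some $\cZ(m,\mu)$ with $m\leq M$ is at least
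\[
c_b\min(\Delta_LM,\ M^{1+b/2})-d-s.
\]
\end{theorem}

\subsection{Statement of the estimates}
Put
\[
H(M)=1+h+\log M,\qquad \Omega(M)=\min(\Delta_LM,M^k),\qquad F(M)=\Delta_L^{-1/2}M^{-k}\sum_\mu\Theta_\mu(i/M).
\]
Let $W(M)$ be the measure of the set of levels with $\min\Lambda_\alpha\leq M$, and let $\cN(M)$ be the number of places which have such a level. A good prime is counted by $\cN(M)$ exactly when it is counted in Theorem \ref{t:gspin}. The two global estimates are as follows.

\begin{proposition}\label{p:global}
We have $h\geq0$. For $M\geq1$,
\[
F(M)=h+\tfrac12\log M+O\big((1+h)M^{-1/2}\big).
\]
\end{proposition}

\begin{proposition}\label{p:parseval}
For $M\geq1$,
\[
W(M)\ll\Delta_L^{1/2}M^kH(M)\Big(\frac{\cN(M)}{\Omega(M)}\Big)^{1/2}.
\]
\end{proposition}

For the local estimates, put $\nu_\alpha=(\Delta_L\disc\Lambda_\alpha)^{-1/2}$ if $\Lambda_\alpha$ has rank $n$, and $\nu_\alpha=0$ otherwise. Let
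\[
\Vol(M)=\int_{\min\Lambda_\alpha\leq M}\nu_\alpha\,d\alpha.
\]

\begin{proposition}\label{p:split}
For every positive integer $a$, every $J\geq1$ and every $M\geq a^2$,
\[
F(M)\leq\Vol(M)+O\big((a^{-1}+e^{-\pi J})H(M)\big)+O\big(a^n\Delta_L^{-1/2}M^{-k}W(JM)\big).
\]
\end{proposition}

\begin{proposition}\label{p:volume}
There are $\eta>0$ and $M_0\geq1$, depending only on $b$, such that if $M\geq M_0$ and $\cN(M)\leq\Omega(M)$, then
\[
F(M)-\Vol(M)\geq\eta H(M).
\]
\end{proposition}

\subsection{Proof of Theorem \ref{t:gspin}}
Choose $a$ and $J$, depending only on $b$, so that the first error term in Proposition \ref{p:split} is at most $\frac\eta2H(M)$. Let $M\geq\max(M_0,a^2)$. We claim that $\cN(JM)\gg\Omega(JM)$.

If $\cN(M)>\Omega(M)$, this follows from $\Omega(JM)\leq J^k\Omega(M)$. Otherwise, Propositions \ref{p:split} and \ref{p:volume} give
\[
W(JM)\gg\Delta_L^{1/2}M^kH(M).
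\]
Since $H(JM)\ll H(M)$, the claim follows from Proposition \ref{p:parseval} applied to $JM$.

Thus $\cN(M)\geq c_b\Omega(M)$ for all $M$ beyond a bound depending only on $b$. Discarding the $d$ embeddings and the $s$ bad primes proves the theorem for these $M$. For the remaining $M$, decrease $c_b$ so that $c_bM^k\leq1$; the assertion is then trivial. \qed

\subsection{The global estimates}

\begin{proof}[Proof of Proposition \ref{p:global}]
The row indexed by $0$ of the matrix of $\rho_L$ for $\tau\mapsto-1/\tau$ has all its entries equal to $e^{-2\pi i(b-2)/8}\Delta_L^{-1/2}$. Also $(it)^k=e^{2\pi i(b+2)/8}t^k$. Theorem \ref{t:mod} therefore gives
\[
\Phi_0(i/t)=-t^k\Delta_L^{-1/2}\sum_\mu\Phi_\mu(it).
\]
Taking $t=1/M$, we obtain for every $M>0$ the functional equation
\begin{equation}\label{e:fe}
F(M)+\Theta_0(iM)=h+\tfrac12\log M+\Delta_L^{-1/2}M^{-k}\big(h-\tfrac12\log M\big).
\end{equation}
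Both terms on the left are nonnegative. At $M=1$ this shows that $h\geq0$ and $\Theta_0(i)\leq2h$. For $M\geq1$, apply \eqref{e:scaling} with $a=\lfloor\sqrt M\rfloor$ to get $\Theta_0(iM)\leq4hM^{-1/2}$. Substituting this in \eqref{e:fe} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:parseval}]
Write $H=H(M)$. We first prove that
\begin{equation}\label{e:L2}
\int_0^1\|\Theta(x+i/M)\|^2dx\ll H^2\big(\Delta_LM^k+M^{2k-1}\big)\ll\frac{H^2\Delta_LM^{2k}}{\Omega(M)}.
\end{equation}
Let $\tau=x+i/M$, and let $\tau'$ be a translate of $\tau$ in the standard fundamental domain. Its imaginary part $y'$ lies in $[\sqrt3/2,M]$. By positivity, and by \eqref{e:fe} evaluated at $1/y'$,
\[
\|\Theta(\tau')\|\leq\sum_\mu\Theta_\mu(iy')\ll H\big(\Delta_L^{1/2}y'^{-k}+1\big).
\]
The same bound holds for $\Phi(\tau')$. As $y^k\|\Phi\|^2$ is invariant, we get
\[
\|\Phi(\tau)\|^2\ll M^kH^2\big(\Delta_L+y'^k\big).
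\]
Now $y'^k$ is one term of the Eisenstein series $\sum_{\gamma\in\Gamma_\infty\backslash\mathrm{SL}_2(\Z)}\operatorname{Im}(\gamma\tau)^k$. This series converges because $k>1$, and its constant term is $y^k+O(y^{1-k})$. Hence $\int_0^1y'^k\,dx\ll M^{k-1}$. Since $\|\Theta(\tau)-\Phi(\tau)\|\leq H$, this proves \eqref{e:L2}.

Let $v$ be a place counted by $\cN(M)$. Its levels with $\min\Lambda_\alpha\leq M$ form an initial segment, of measure $W_v$ say. This segment has a last element. At a prime, this holds because $F(M)$ is finite. At an embedding $\sigma$, only finitely many nonzero vectors satisfy $Q+R_\sigma\leq M$, and each has $R_\sigma>0$.

Choose a shortest nonzero vector $\lambda_v$ at the last level. It belongs to the lattice of every earlier level at $v$, and the quadratic form of that lattice takes on it a value at most $M$. So it contributes at least $e^{-2\pi}W_v$ to the Fourier coefficient of $x\mapsto\Theta(x+i/M)$ indexed by $Q(\lambda_v)$ and the class of $\lambda_v$ in $L^\vee/L$. All other contributions are nonnegative. Therefore $e^{-2\pi}W(M)=e^{-2\pi}\sum_vW_v$ is bounded by a sum of at most $\cN(M)$ distinct Fourier coefficients. The proposition follows from the Cauchy--Schwarz inequality, Parseval's identity and \eqref{e:L2}.
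\end{proof}

\section{Bounding the local contributions}\label{s:local}

\subsection{Comparison of scales}

\begin{proof}[Proof of Proposition \ref{p:split}]
Put $t=1/M$. We divide the levels in \eqref{e:total} into three classes.

Suppose first that $\min\Lambda_\alpha\leq M/a^2$. Then $\theta^*_{\Lambda_\alpha}(a^2t)\geq e^{-2\pi}$. By Lemma \ref{l:theta}(2) or (3), according to the rank,
\[
\theta^*_{\Lambda_\alpha}(t)\leq\Delta_L^{1/2}M^k\nu_\alpha+(1+e^{2\pi})a^{n-1}\theta^*_{\Lambda_\alpha}(a^2t).
\]
Using also \eqref{e:scaling} and $n=2k$, these levels and the boundary term together contribute to $F(M)$ at most
\[
\Vol(M)+(1+e^{2\pi})a^{-1}F(M/a^2).
\]

If $M/a^2<\min\Lambda_\alpha\leq JM$, then $\theta_{\Lambda_\alpha}(t)\ll a^n$ by Lemma \ref{l:theta}(2) and (4). These levels contribute $O(a^n\Delta_L^{-1/2}M^{-k}W(JM))$.

If $\min\Lambda_\alpha>JM$, then $\theta^*_{\Lambda_\alpha}(t)\leq e^{-\pi J}\theta^*_{\Lambda_\alpha}(t/2)$. These levels contribute at most $2^ke^{-\pi J}F(2M)$.

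Finally, $F(M/a^2)$ and $F(2M)$ are $O(H(M))$ by Proposition \ref{p:global}.
\end{proof}

\subsection{Lattices of full rank}
Define the \emph{modulus} of a level $(\fP,j)$ above $p$ to be $p^{\lceil j/e_\fP\rceil}$. Each $\fP$ above $p$ has $e_\fP$ levels of any given modulus $p^i$. The total mass of the levels of modulus $p^i$ is therefore
\begin{equation}\label{e:mass}
\sum_{\fP\mid p}e_\fP a_\fP=\log p.
\end{equation}
The next lemma replaces the deformation theory used in \cite{SSTT}. For homomorphisms of elliptic curves, relations between Gram determinants and orders of lifting go back to Gross--Keating \cite{GK}, and one is used in \cite{DFW}.

\begin{lemma}\label{l:disc}
If $\alpha=(\sigma,u)$, then $\nu_\alpha=(2u-1)^{-1}$. If $\alpha=(\fP,j)$ has modulus $p^i$, then $\nu_\alpha\leq p^{-i}$.
\end{lemma}

\begin{proof}
The form $Q+uR_\sigma$ equals $Q$ on $z_\sigma^\perp$ and $-(2u-1)Q$ on the plane $z_\sigma$. So $\disc\Lambda_{\sigma,u}=(2u-1)^2/\Delta_L$, which proves the first statement.

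For the second, we may assume that $\Lambda=\Lambda_{\fP,j}$ has rank $n$, so that $\fP$ is good. We show that $\Delta_L\disc\Lambda$ is an integer divisible by $p^{2i}$. It is integral at each $\ell\neq p$ by (V1).

At $p$, use (V2) and put $\Lambda^\diamond=V_0(\cA^\diamond_{\cO/\varpi^j})$. This lattice has rank $n^\diamond=b^\diamond+2$. Since $L^\diamond$ is self-dual at $p$, the numbers $\disc L'$ and $\Delta_L$ have the same $p$-adic valuation, and the image of $L^\diamond$ in $L^\vee/L$ has index prime to $p$. The orthogonal projection of $\Lambda^\diamond$ to $\Lambda$ thus has kernel $L'$ and image of index prime to $p$. Hence $\disc\Lambda^\diamond$ and $\Delta_L\disc\Lambda$ have the same $p$-adic valuation.

By (V3), the pairing on $\Lambda^\diamond\otimes\cO/\varpi^j$ factors through $(\mathrm{Fil}^1)^\perp/\mathrm{Fil}^1$, which is free of rank $n^\diamond-2$. By the Smith normal form, at least two elementary divisors of the Gram matrix of $\Lambda^\diamond$ vanish in $\cO/\varpi^j$. They are integers, so both are divisible by $p^{\lceil j/e_\fP\rceil}=p^i$.
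\end{proof}

\begin{proof}[Proof of Proposition \ref{p:volume}]
Assume that $M\geq3$ and $\cN(M)\leq\Omega(M)$. Put
\[
Z=\Omega(M)M^{1/8},\qquad M_1=M^{11/12}.
\]
Then $3\leq Z\leq M^{k+1}$. Since $\Omega(M)\leq\Delta_L^{1/2}M^{(k+1)/2}$ and $k\geq3/2$, we also have
\begin{equation}\label{e:Z}
Z\leq\Delta_L^{1/2}M^{k/2+5/8}\leq\Delta_L^{1/2}M_1^k.
\end{equation}

By Lemma \ref{l:disc}, the archimedean levels contribute at most $\int_1^\infty\frac{du}{2u(2u-1)}\leq1$ to $\Vol(M)$. The finite levels in $\Vol(M)$ lie above at most $\Omega(M)$ rational primes. For each such $p$, Lemma \ref{l:disc} and \eqref{e:mass} show that the levels of modulus greater than $Z$ contribute at most
\[
\sum_{i:\ p^i>Z}\frac{\log p}{p^i}\leq\frac{2\log Z}Z.
\]
Their total contribution is at most $2M^{-1/8}\log Z=O(1)$. Thus $\Vol(M)\leq V+O(1)$, where $V$ is the integral of $\nu_\alpha$ over all finite levels of modulus at most $Z$.

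We bound $V$ in two ways. Lemma \ref{l:disc}, \eqref{e:mass} and Mertens' estimate give
\begin{equation}\label{e:first}
V\leq\sum_{p^i\leq Z}\frac{\log p}{p^i}\leq(k+1)\log M+O(1).
\end{equation}
On the other hand, Lemma \ref{l:theta}(3) gives
\[
\nu_\alpha\leq\Delta_L^{-1/2}M_1^{-k}\big(\theta^*_{\Lambda_\alpha}(1/M_1)+1\big).
\]
The levels in question have total mass $\sum_{p^i\leq Z}\log p=O(Z)$, by \eqref{e:mass} and Chebyshev's estimate. So \eqref{e:total}, \eqref{e:Z} and Proposition \ref{p:global} give
\begin{equation}\label{e:second}
V\leq F(M_1)+O(1)\leq h+\tfrac{11}{24}\log M+O\big(1+hM^{-11/24}\big).
\end{equation}

Let $\epsilon=1/(48(k+1))$. Adding $\epsilon$ times \eqref{e:first} to $1-\epsilon$ times \eqref{e:second}, we find
\[
\Vol(M)\leq(1-\epsilon)h+\tfrac{23}{48}\log M+O\big(1+hM^{-11/24}\big).
\]
By Proposition \ref{p:global}, it follows that
\[
F(M)-\Vol(M)\geq\epsilon h+\tfrac1{48}\log M-O\big(1+hM^{-11/24}\big).
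\]
This is at least $\frac\epsilon2H(M)$ once $M$ exceeds a bound depending only on $b$.
\end{proof}

\section{Applications}\label{s:app}

\subsection{The period point of a K3 surface}\label{ss:period}
Let $K$, $X$ and $S$ be as in the introduction, with $\rho\leq19$, and fix $\overline K\subset\C$. Let $T$ be the transcendental lattice of $X_\C$, with the form $Q(\lambda)=-\lambda^2/2$. Choose a maximal even lattice $L\supset T$ in $T_\Q$. It has signature $(b,2)$ with $1\leq b=20-\rho\leq19$. As $\Delta=[L:T]^2\Delta_L$, we have $\Delta_0\leq\Delta_L\leq\Delta$.

The Hodge structure of $T$ defines a point $Y\in\cM(\C)$, which is generic by the Lefschetz $(1,1)$ theorem. The next proposition shows that it is algebraic, and we put $h(X)=h(Y)$.

\begin{proposition}\label{p:period}
The point $Y$ is defined over an extension $K'/K$ of absolutely bounded degree with the following property. If $\fP'$ is a prime of $K'$ above $\fP\notin S$, then $Y$ extends to a point of $\cM$ over the integers of $K'_{\fP'}$, and
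\[
\delta_\fP\leq2\min\Lambda_{\fP',1}.
\]
\end{proposition}

\begin{proof}
For an even lattice $L_1$ of signature $(*,2)$, let $\Sh(L_1)$ be the Shimura variety of $\mathrm{SO}(L_1)$ whose level is the discriminant kernel. Choose a primitive polarization $\xi$ of $\XK$, and let $L_\xi=\xi^\perp\subset H^2(X_\C,\Z)$, with its sign changed. Let $N_\xi$ be the orthogonal complement of $T$ in $L_\xi$. It is definite of rank $\rho-1$. We have finite morphisms over $\Q$
\[
\Sh(L_\xi)\longleftarrow\Sh(T)\longrightarrow\Sh(L)\longleftarrow\cM_\Q.
\]

By Minkowski's bound for finite subgroups of $\mathrm{GL}_{19}(\Z)$, the Galois action on $\Pic(\XK)$ becomes trivial over an extension of bounded degree. The period map to $\Sh(L_\xi)$ is defined over $\Q$ on a double cover of the moduli stack of polarized K3 surfaces \cite[\S5]{MP15}. So the period point in the coarse space of $\Sh(L_\xi)$ has bounded degree over $K$.

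Its fiber in $\Sh(T)$ has at most $|\mathrm O(N_\xi)|$ points. Indeed, an isomorphism between the images of two points of this fiber preserves the lattice $N_\xi$ of Hodge classes, and if it is the identity on $N_\xi$, it is an isomorphism of the two points. The order $|\mathrm O(N_\xi)|$ is again bounded by Minkowski's theorem. The map $\cM_\Q\to\Sh(L)$ is bijective on geometric points, so $Y$ has bounded degree over $K$ on the coarse space. Now lift it to the cover which trivializes $\cA[4]$. This cover is a scheme and has bounded degree. We obtain the field $K'$, over which $\cA_Y[4]$ is constant.

Fix a prime of $\overline K$ above $\fP'$, of residue characteristic $p\nmid2\Delta$. The point $Y$ does not depend on $\xi$, so we may now choose $\xi$ ample on the reduction and with $p\nmid\xi^2$. To do so, take a class whose square is prime to $p$, add a large multiple of $p$ times a relatively ample class, and pass to the primitive class on the same ray. The lattices $T$, $L$ and $L_\xi$ are then self-dual at $p$, and $[L:T]$ is prime to $p$. The morphisms above extend to finite morphisms of the smooth models over $\Z_{(p)}$ \cite[\S4.4]{AGHMP}, and the period map extends as well \cite[\S5]{MP15}. Thus $\cA_Y$ has potentially good reduction at $\fP'$. It has good reduction because $\cA_Y[4]$ is constant and $p$ is odd. By the extension property of $\cM$, the point $Y$ extends over the integers of $K'_{\fP'}$.

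By \cite[Theorem 5.17]{MP15}, the special endomorphisms at the reduction of the period point for $L_\xi$ form the lattice $\xi^\perp\subset\Pic(\XP)$, with its sign changed, compatibly with $\ell$-adic realizations. After tensoring with $\Z_{(p)}$, those for $T$, and hence those for $L$, form the orthogonal complement of $N_\xi$ in this lattice \cite[\S4.5]{AGHMP}. So any $\lambda\in\Lambda_{\fP',1}$ gives a class in $\Pic(\XP)\otimes\Z_{(p)}$, orthogonal to $\Pic(\XK)$ and of square $-2Q(\lambda)$.

For $\ell\neq p$, the realization of this class lies in $L^\vee\otimes\Z_\ell\subset T^\vee\otimes\Z_\ell$. Since $H^2(X_\C,\Z)$ is unimodular, there is $\lambda'\in\Pic(\XK)^\vee$ such that $D=\lambda+\lambda'$ lies in $H^2(\XP,\Z_\ell(1))$ for all $\ell\neq p$. By the Kummer sequence, $\Pic(\XP)\otimes\Z_\ell$ is saturated in this group. The class $\lambda'$ is $p$-integral because $p\nmid\Delta$. Hence $D\in\Pic(\XP)$ and $-(D^\perp)^2=2Q(\lambda)$.
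\end{proof}

\subsection{Proofs of the results of the introduction}

\begin{proof}[Proof of Theorem \ref{t:K3}]
Since $|S|\geq1$, we may assume $M\geq2$ by taking $c$ small. Let $\mathcal P(M)$ be the set of primes $\fP\notin S$ lying below some $\fP'$ with $\min\Lambda_{\fP',1}\leq M/2$. By Proposition \ref{p:period}, they all satisfy $\delta_\fP\leq M$, and every bad prime of $Y$ lies above $S$. Also $[K':\Q]\leq2[K':K]\,|S|$. Theorem \ref{t:gspin} gives
\[
c_b\,\Omega(M/2)\leq[K':K]\big(|\mathcal P(M)|+3|S|\big).
\]
As $b$ and $[K':K]$ are absolutely bounded, there is an absolute constant $c\in(0,1]$ such that
\begin{equation}\label{e:final}
|\mathcal P(M)|+|S|\geq c\min(\Delta_0M,M^{11-\rho/2})\geq cM.
\end{equation}
This proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:size}]
Take $M=3N/c$. Then $|\mathcal P(M)|\geq2N$ by \eqref{e:final}. For $\fP'$ not above $S$, the level $(\fP',1)$ has mass $\log\mathrm N\fP'/[K':\Q]$. By \eqref{e:total},
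\[
\sum_{\fP\in\mathcal P(M)}\log\mathrm N\fP\leq[K':\Q]\,W(M)\leq e^{2\pi}[K':\Q]\,\Delta^{1/2}M^kF(M).
\]
For each of the $N$ primes of least norm in $\mathcal P(M)$, the number $\log\mathrm N\fP$ is at most $1/N$ times this sum. We conclude by Proposition \ref{p:global}, since $k-1=10-\rho/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:elliptic}]
The Kummer surface $X$ of $E\times E'$ has $\rho=18$ and $\Delta=16$, and it has a smooth projective model over $\cO_{K,S}$. Pull a class $D\in\Pic(\XP)$ back along the degree two map from the blow-up of the abelian surface. Its component orthogonal to the two factors and to the exceptional curves is the class of a homomorphism $\phi$ between the reductions of $E$ and $E'$, and has square $-2\deg\phi$. This component is the pullback of $D^\perp$, so $\deg\phi=-(D^\perp)^2$. Now apply Theorem \ref{t:K3}.
\end{proof}

\subsection{Optimality}\label{ss:optimal}
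Below, $\varphi_m\in\Z[t,t']$ is the classical modular polynomial of level $m$, which is monic in $t$. If two elliptic curves over a field are related by an isogeny of degree at most $M$, their $j$-invariants are a zero of $\prod_{m\leq M}\varphi_m$.

\subsubsection{The hypothesis $\rho\leq19$ is necessary}
Let $\rho=20$, and let $\fP\in NL$ lie above $p$. Divisor classes map to $\mathrm{Fil}^1H^2_{\mathrm{dR}}(\XP)$, on which the cup product has rank $20$. So $p$ divides the Gram determinant of any $21$ divisor classes, and in particular $p\leq\Delta\delta_\fP$. The number of primes with $\delta_\fP\leq M$ is therefore $O_{X,K}(M/\log M)$.

\subsubsection{The term $|S|$ is necessary}
This is so even when $S$ consists only of the places above $2$ and $\infty$. Let $j$ be a root of $\prod_{m\leq M}\varphi_m(t,0)=1$. Then $j$ is an algebraic integer and each $\varphi_m(j,0)$ with $m\leq M$ is a unit. Take curves $E$ and $E'$ with invariants $j$ and $0$, over a number field where both have good reduction everywhere. Since $j=\varphi_1(j,0)$ is a unit, $E$ is ordinary above $2$, whereas $E'$ is supersingular there. So the curves are not geometrically isogenous. By the proof of Corollary \ref{c:elliptic}, their Kummer surface has no odd prime with $\delta_\fP\leq M$.

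\subsubsection{Linear growth is optimal under Hypothesis H}
Schinzel's Hypothesis H asserts that finitely many irreducible monic polynomials in $\Z[t]$, whose product has no fixed prime divisor, take prime values simultaneously at infinitely many integers.

Fix a curve $E'/\Q$ without complex multiplication and with invariant $j'\in\Z$. By Serre's open image theorem \cite{Ser}, the number of irreducible factors of $\varphi_m(t,j')$ is bounded independently of $m$. Thus $g(t)=\prod_{m\leq M}\varphi_m(t,j')$ has $O(M)$ irreducible factors. It has no fixed prime divisor: every $\F_p$ contains both an ordinary and a supersingular invariant, and one of these is not isogenous to $j'$ modulo $p$.

Under Hypothesis H, there are then infinitely many integers $j$ for which $g(j)$ has $O(M)$ prime factors. By the open image theorem again, we may choose $j$ to be the invariant of a curve $E/\Q$ which is not geometrically isogenous to $E'$. The field $K=\Q(E[4],E'[4])$ has bounded degree, and over it both curves have good reduction at all odd primes. For their Kummer surface we may therefore take $|S|=O(1)$, and only $O(M)$ primes satisfy $\delta_\fP\leq M$.

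\end{document}
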